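\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\WW}{\mathbb W}
\newcommand{\PPP}{\mathfrak P}
\newcommand{\XX}{\mathcal X}
\newcommand{\RR}{\mathcal R}
\newcommand{\AAA}{\mathcal A}
\newcommand{\VV}{\mathcal V}
\newcommand{\CC}{\mathcal C}
\newcommand{\GG}{\mathcal G}
\newcommand{\II}{\mathcal I}
\newcommand{\JJ}{\mathcal J}
\newcommand{\UU}{\mathcal U}
\newcommand{\dd}{\mathrm d}

\title{Exponential mixing for the weakly damped stochastic nonlinear Schr\"odinger equation on the line with arbitrarily degenerate noise}
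\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the damped defocusing cubic Schr\"odinger equation on the real line with an additive noise that is white in time and of class $H^4$ in space. For every positive damping, the stationary measure is unique in $H^1$ and exponentially mixing, provided that the spatial profiles of the noise are not all even, or all odd, about one point. If they are, the same conclusion holds in the subspace of functions with that symmetry. No other non-degeneracy is needed, and one real Brownian motion is enough. The proof is by coupling. The exponential rate comes from an interaction Morawetz estimate, and the controllability of the linearized equation comes from Lie brackets computed on the level sets of a single profile.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is concerned with the ergodic properties of the stochastic nonlinear Schr\"odinger (NLS) equation
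\begin{equation}\label{NLS}
\partial_tu+\alpha u-i\partial_x^2u+i|u|^2u=\partial_tW,\qquad u(0)=u_0,\qquad x\in\R .
\end{equation}
The damping $\alpha>0$ is arbitrary, and
\begin{equation}\label{noise}
W_t=\sum_{j\ge1}\beta_j(t)g_j,\qquad \sum_{j\ge1}\|g_j\|_{H^4}^2<\infty ,
\end{equation}
where the $\beta_j$ are independent standard real Brownian motions and the profiles $g_j$ are complex-valued. We exclude only the case $W=0$, and number the profiles so that $g_1\ne0$. All the others may vanish.

For $u_0\in H^1$, problem \eqref{NLS} has almost surely a unique solution in $C(\R_+;H^1)$, and the solutions form a Feller family; see \cite{DD03,NP26}. Its transition function is denoted by $P_t(u,\cdot)$ and its Markov semigroups by $\PPP_t$ and $\PPP_t^*$. A probability measure is stationary if it is fixed by every $\PPP_t^*$.

The deterministic part of the equation commutes with the \emph{reflections}
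\[
f(x)\mapsto \pm f(2a-x),\qquad a\in\R .
\]
A non-zero function in $L^2$ is fixed by at most one of them, because two different centers would make its modulus periodic. We call the noise \emph{symmetric} if some reflection fixes all the $g_j$. In that case $\XX^s$ denotes the subspace of $H^s$ fixed by this reflection. Otherwise we put $\XX^s=H^s$. The space $\XX:=\XX^1$ is invariant for \eqref{NLS}.

\begin{maintheorem}
Let $\alpha>0$, and let $W$ be any noise of the form \eqref{noise}. Then \eqref{NLS} has exactly one stationary measure $\nu$ in $\mathcal P(\XX)$, and there are $C,\gamma>0$ such that
\begin{equation}\label{mixing}
\|\PPP_t^*\lambda-\nu\|^*_{L(H^1)}\le C\Big(1+\int\|u\|_{H^1}\,\lambda(\dd u)\Big)e^{-\gamma t}
\end{equation}
for all $\lambda\in\mathcal P(\XX)$ and $t\ge0$. In particular, if the noise is not symmetric, then uniqueness and \eqref{mixing} hold in all of $\mathcal P(H^1)$.

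For every noise, symmetric or not, each stationary measure in $\mathcal P(H^1)$ is concentrated on $H^4$ and has finite moments of all orders there.
\end{maintheorem}

The closest earlier result is the theorem of Nersesyan and Pan \cite{NP26}. Their profiles are $b_je_j$ and $ib_je_j$, where $\{e_j\}$ is an orthonormal basis of $L^2(\R;\R)$. Besides \eqref{noise}, they assume a weighted summability condition and require $b_1,\dots,b_{N_0}\neq0$, with $N_0$ depending on $\alpha$, the basis and the size of the noise. They obtain uniqueness in $\mathcal P(H^2)$, and convergence at every polynomial rate for initial laws with a finite $20$th moment in $H^2$. The Main Theorem contains this result and strengthens it in three ways.

First, the rate is exponential. Second, the phase space is $H^1$, a first moment suffices, and no stationary measure charges $H^1\setminus H^2$. The exponential rate and this last question were both left open in \cite{NP26}. Third, the weight is removed, and $N_0$ depends on the basis alone: it can be taken as the first index for which $e_1,\dots,e_{N_0}$ are not fixed by a common reflection. Thus $N_0=2$ for the Hermite basis, and $N_0=1$ if $e_1$ is neither even nor odd about any point. Even the noise $\beta(t)g(x)$, with one real Brownian motion and a non-symmetric bump $g\in H^4$ of arbitrarily small support, gives exponential mixing in $H^1$ for every $\alpha>0$.

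For a symmetric noise we do not decide whether further stationary measures exist outside $\XX$. In finite-dimensional systems with an invariant subspace, transverse instability can produce such measures \cite{BBP25}.

We next recall other related work. Existence of stationary measures on the whole space is proved in \cite{EKZ17}. Debussche and Odasso \cite{DO05} obtained polynomial mixing on an interval when many modes are forced. For large damping, uniqueness and polynomial mixing on $\R^d$ are in \cite{BFZ23,NS25}. Exponential mixing on the circle is known for bounded noises \cite{CXZZ25,CXZ26}, and on the line for the white-forced Ginzburg--Landau equation \cite{NZ24}. The theory of highly degenerate white noise was developed for parabolic equations in \cite{MP06,HM06}. Recently Liu and Lu \cite{LL26} proved a spectral gap for the cubic wave equation on $\mathbb T^3$, and Liu, Lu and Shi \cite{LLS26} proved polynomial mixing for the cubic NLS equation on $\mathbb T^3$. Both papers assume saturation, which means that the iterated cubic products of the profiles span a dense subspace. A single profile $g$ on the line is never saturating: its products have the form $g\,\phi(|g|)$, and $|g|$ takes each intermediate value at least twice.

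Our coupling follows the scheme of \cite{KNS20,CXZ26,LL26,LLS26}. The difference of two solutions evolves by a contraction plus a compact operator, and the compact part is cancelled by a finite-dimensional shift of the noise. From \cite{LL26} we also borrow the use of a negative Sobolev norm and of an exponentially weighted H\"older distance. Two further ingredients are needed here.

The first concerns the rate. On a unit time interval, differences grow at most like $\exp(C\int\|u\|_{L^\infty}^2\dd t)$, up to a polynomial factor. The mass and the square root of the energy have exponential moments, but Sobolev inequalities do not bound $\|u\|^2_{L^\infty}$ linearly by them. The interaction Morawetz identity of \cite{PV09,CGT09} does so after integration in time (Lemma~\ref{L:exp}).

The second replaces saturation. The bracket of the drift with a profile $g$ acts pointwise in $x$. We show that it generates all polynomials in $u/g$, with coefficients that are functions of $|g|$. Controllability then reduces to separating the finitely many points of one level set of $|g|$ by the values of $u/g$. A computation for the free equation shows that a reflection is the only obstruction. This argument needs regular trajectories, so we apply it to invariant measures and then pass to arbitrary $H^1$ data by averaging in time.

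Section~\ref{S:2} studies the equation for the difference of two solutions. Section~\ref{S:3} proves controllability of the linearized equation, and Section~\ref{S:4} proves the Main Theorem. The Appendix contains the moment estimates and other auxiliary facts.

\subsection*{Notation}

\emph{Function spaces.} Spaces of complex functions are regarded as real vector spaces. We write $\langle u,v\rangle=\operatorname{Re}\int u\bar v\,\dd x$, $\|\cdot\|$ for the norm of $L^2$, and $\|\cdot\|_s$ for the norm of $H^s$. In $L^p_xL^q_t$ the time norm is taken first. We set
\begin{gather*}
S(t)=e^{t(i\partial_x^2-\alpha)},\qquad B(u)=i\partial_x^2u-\alpha u-i|u|^2u,\\
\mathcal H(u)=\tfrac12\|\partial_xu\|^2+\tfrac14\|u\|_{L^4}^4,\qquad
V(u)=\big(1+\|u\|^4+\mathcal H(u)\big)^{1/2}.
\end{gather*}
Then $C^{-1}\|u\|_1\le V(u)\le C(1+\|u\|_1^2)$.

\smallskip\noindent
\emph{Measures.} $\mathcal P(X)$ is the set of Borel probability measures on $X$, and $\|\cdot\|_{\rm var}$ is the total variation distance. The distance $\|\mu_1-\mu_2\|^*_{L(H^1)}$ is the supremum of $|\int f\,\dd\mu_1-\int f\,\dd\mu_2|$ over all $f:H^1\to\R$ with $\sup|f|+\operatorname{Lip}f\le1$.

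\smallskip\noindent
\emph{Constants.} The constants $C,c>0$ vary from line to line, while $\CC_0,\CC_1,\dots$ are fixed. All of them may depend on $\alpha$ and on the noise. The letter $T$ denotes a positive integer.

\section{Estimates for the difference of two solutions}\label{S:2}

We use two classical inequalities for the free group \cite{KR83,KPV91}:
\begin{equation}\label{KPV}
\|e^{it\partial_x^2}f\|_{L^4_xL^\infty_t}\le C\|f\|_{1/4},\qquad
\Big\||\partial_x|^{1/2}\!\int e^{-it\partial_x^2}F_t\,\dd t\Big\|\le C\|F\|_{L^1_xL^2_t}.
\end{equation}
By the first one and Minkowski's inequality, a solution of $\partial_ty=(i\partial_x^2-\alpha)y+f$ on an interval $I\ni t_0$ of length at most $T$ satisfies
\begin{equation}\label{max}
\|y\|_{L^4_xL^\infty_t(\R\times I)}\le C_T\big(\|y_{t_0}\|_{3/4}+\|f\|_{L^1(I;H^{3/4})}\big).
\end{equation}

Let $E_T$ be the separable Banach space of paths $\omega\in W^{1/3,4}(0,T;\XX^4)$ with $\omega_0=0$. By the Sobolev embedding in time and Fubini's theorem, it embeds into $C([0,T];H^4)$ and into $L^4_xL^\infty_t$. The law $\WW$ of $W$ is a centered Gaussian measure on $E_T$. Its support contains all smooth paths that start at zero and take values in the real span of finitely many $g_j$.

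The \emph{solution with data} $(u_0,\omega)\in H^{3/4}\times E_T$ is $u=U+\omega$, where
\begin{equation}\label{mild}
U_t=S(t)u_0+\int_0^tS(t-s)\big((i\partial_x^2-\alpha)\omega_s-i|u_s|^2u_s\big)\dd s .
\end{equation}
Since $H^{3/4}$ is an algebra, the set $\mathcal O_T$ of data for which the solution exists on $[0,T]$ is open. By \eqref{max}, the solution map is continuous from $\mathcal O_T$ to
\[
\mathcal Z:=C([0,T];H^{3/4})\cap L^4_xL^\infty_t .
\]
The inequality $\||u|^2u\|_s\le C\|u\|^2_{L^\infty}\|u\|_s$ propagates regularity. If $u_0\in H^1$, then $u\in C([0,T];H^1)$, with continuous dependence on the data in $H^1\times E_T$, and $(u_0,\omega)\in\mathcal O_T$ for $\WW$-almost every $\omega$. If $u_0\in H^4$, then almost surely $u\in C([0,T];H^4)$, because the stochastic convolution $\int_0^tS(t-s)\dd W_s$ is continuous in $H^4$.

For $s>0$ and an interval $I$, put $[f]_{s,I}=\|f\|_{L^2(I;H^s)}+\|f\|_{L^4_xL^\infty_t(\R\times I)}$.

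\begin{lemma}\label{L:smooth}
If $s>0$, $|I|\le T$ and $t_0,t\in I$, then
\[
\Big\|\int_{t_0}^tS(t-\tau)(f_1f_2f_3)_\tau\,\dd\tau\Big\|_{s+3/8}\le C_{s,T}\prod_{j=1}^3[f_j]_{s,I}.
\]
\end{lemma}

\begin{proof}
Let $\mathsf P_M$ be the Littlewood--Paley projection to $M/2\le|\xi|\le2M$, for dyadic $M\ge1$. Write $f_j=f_j^-+f_j^+$, where $f_j^-$ is a smooth truncation to $|\xi|\le M/10$. Then $\mathsf P_M(f_1^-f_2^-f_3^-)=0$. Each of the other seven products contains a factor $f_j^+$, whose norm in $L^2_{t,x}$ is at most $CM^{-s}[f_j]_{s,I}$. We estimate the two remaining factors in $L^4_xL^\infty_t$, where the truncations are uniformly bounded because they are convolutions in $x$. The product is thus bounded in $L^1_xL^2_t$ by $CM^{-s}\prod[f_j]_{s,I}$.

By the second inequality in \eqref{KPV}, the $\mathsf P_M$-part of the integral has $L^2$-norm at most $CM^{-s-1/2}\prod[f_j]_{s,I}$. These bounds are summable against $M^{s+3/8}$. The frequencies $|\xi|\le1$ are controlled by $\|f_1f_2f_3\|_{L^1_{t,x}}\le C\prod[f_j]_{s,I}$.
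\end{proof}

For $u,v\in\mathcal Z$, consider the real-linear equation
\begin{equation}\label{lin}
\partial_tw=(i\partial_x^2-\alpha)w-iQ_tw,\qquad Qw=(|u|^2+|v|^2)w+uv\bar w .
\end{equation}
Let $\RR^{u,v}(t,s)$, $s,t\in[0,T]$, be its propagator in $H^{3/4}$ from time $s$ to time $t$. For $v=u$, equation \eqref{lin} is the linearization $\partial_tw=DB(u)w$. Write $g=g_1$, let $\mathscr C$ be the space of paths $h_t=\eta(t)g$ with $\eta\in C^\infty([0,T];\R)$ and $\eta(0)=0$, and put
\[
\AAA^{u,v}h=\int_0^T\RR^{u,v}(T,s)\dot h_s\,\dd s .
\]
Since $Q(v-u)=|v|^2v-|u|^2u$, the solutions $u,v$ with data $(u_0,\omega)$ and $(v_0,\omega+h)$, $h\in\mathscr C$, satisfy
\begin{equation}\label{diff}
v_T-u_T=\RR^{u,v}(T,0)(v_0-u_0)+\AAA^{u,v}h .
\end{equation}
For a trajectory $u$ in $H^1$, define
\[
\Lambda_k(u)=\sup_{k\le t\le k+1}V(u_t)+\int_k^{k+1}\|u_t\|^2_{L^\infty}\dd t .
\]

\begin{proposition}\label{P:R}
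For $u,v\in\mathcal Z$, the operators $\RR^{u,v}(t,s)$ extend boundedly to $H^{-1}$ and have the following properties.
\begin{itemize}
\item[(i)] They depend continuously on $(u,v)\in\mathcal Z^2$ in the norm of $\mathcal L(H^{-1})$, uniformly in $s,t$.
\item[(ii)] The operator $\RR^{u,v}(T,0)-S(T)$ is compact in $H^{-1}$.
\item[(iii)] There is $\CC_0$, independent of $T$, such that for $u,v\in\mathcal Z\cap C([0,T];H^1)$,
\[
\|\RR^{u,v}(T,0)\|_{\mathcal L(H^{-1})}\le e^{\Lambda(u)+\Lambda(v)},\qquad \Lambda:=\CC_0\sum_{k=0}^{T-1}\Lambda_k .
\]
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: duality.} The operator $-\partial_x^2+Q_t$ is symmetric for $\langle\cdot,\cdot\rangle$. Hence $e^{2\alpha t}\langle iw_t,w'_t\rangle$ is constant for any two solutions of \eqref{lin}, that is,
\begin{equation}\label{dual}
\langle i\RR(t,s)a,b\rangle=e^{-2\alpha(t-s)}\langle ia,\RR(s,t)b\rangle .
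\end{equation}
The same identity holds for $S$. It is therefore enough to prove the corresponding statements in $H^1$ with the two times exchanged.

\emph{Step 2: continuity and compactness.} By the algebra property and \eqref{max}, the operator $a\mapsto\RR^{u,v}(\cdot,s)a$ belongs to $\mathcal L(H^{3/4},\mathcal Z)$ and is locally Lipschitz in $(u,v)$, uniformly in $s$. By Lemma~\ref{L:smooth}, the same is true of $\RR^{u,v}(t,s)-S(t-s)$ in $\mathcal L(H^{3/4},H^{9/8})$. This gives boundedness and (i).

Let $a_n\rightharpoonup0$ in $H^1$. The functions $w^n_t=\RR(t,T)a_n$ are uniformly bounded and tend to zero pointwise. By dominated convergence, $Qw^n\to0$ in $L^1_tL^2_x$. So $(\RR(0,T)-S(-T))a_n$ tends to zero in $L^2$. Being bounded in $H^{9/8}$, it tends to zero in $H^1$. This gives (ii).

\emph{Step 3: growth.} On $[k,k+1]$, put $m=1+\|u\|^2_{L^\infty}+\|v\|^2_{L^\infty}$ and $\kappa=\sup_t(\|u_t\|_1^2+\|v_t\|_1^2)$. A solution of \eqref{lin} in $H^1$ satisfies
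\[
\Big|\frac{\dd}{\dd t}\|w\|\Big|\le Cm\|w\|,\qquad
\Big|\frac{\dd}{\dd t}\|\partial_xw\|\Big|\le Cm\|\partial_xw\|+C\kappa\|w\|_{L^\infty}.
\]
Moreover, $\kappa\|w\|_{L^\infty}\le\kappa\|w\|^{1/2}\|\partial_xw\|^{1/2}\le\|\partial_xw\|+\kappa^2\|w\|$. So $y=\|\partial_xw\|+(1+\kappa^2)\|w\|$ obeys $|\dot y|\le Cmy$, and
\[
\|\RR(k,k+1)\|_{\mathcal L(H^1)}\le C(1+\kappa^2)\exp\Big(C\int_k^{k+1}m\,\dd t\Big)\le e^{\CC_0(\Lambda_k(u)+\Lambda_k(v))}.
\]
Multiplying over $k$ gives (iii).
\end{proof}

If $u$ and $v$ take values in $\XX^{3/4}$, then $\RR^{u,v}$ preserves $\XX$ and $\XX^{-1}$.

\section{Controllability of the linearized equation}\label{S:3}

We call $\omega\in E_T$ \emph{rough} if it takes values in the closed real span of the $g_j$ and has the following property: for every $j$ and every rational $t\in[0,T)$, there are positive numbers $\tau_n\to0$ and $b_n\to0$ such that
\begin{equation}\label{rough}
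\sqrt{\tau_n}/b_n\to0,\qquad (\omega_{t+\tau_n}-\omega_t)/b_n\to g_j\quad\text{in }H^4 .
\end{equation}
This is a variant of the true roughness of \cite{FS13}. Almost every path is rough. Indeed, let $W'=W-\beta_jg_j$ and $M\in\mathbb N$. By scaling and independence, the events
\[
\big\{\beta_j(t+1/n)-\beta_j(t)\ge Mn^{-1/2},\quad \|W'_{t+1/n}-W'_t\|_4\le n^{-1/2}\big\}
\]
have a positive probability that does not depend on $n$. By Blumenthal's zero-one law, almost surely infinitely many of them occur. As $M$ is arbitrary, \eqref{rough} holds with $b_n$ equal to suitable increments of $\beta_j$.

\begin{proposition}\label{P:control}
There is an open set $\GG\subset\XX$, invariant under multiplication by positive numbers, with the following properties.
\begin{itemize}
\item[(i)] It contains $\int_0^1S(1-s)\dot h_s\,\dd s$ for some smooth path $h$ that starts at zero and takes values in the real span of finitely many $g_j$.
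\item[(ii)] Let $T\ge1$, and let $u\in C([0,T];\XX^4)$ be a solution driven by a rough path. If $u_t\in\GG$ for some $t\in[0,T]$, then $\AAA^{u,u}(\mathscr C)$ is dense in $\XX^{-1}$.
\end{itemize}
\end{proposition}

The proof rests on two lemmas. Put $r=|g|^2$. Let $\mathbb I=(a,\infty)$ if the noise is symmetric about the point $a$, and let $\mathbb I=\R$ otherwise. The function $r$ is of class $C^1$ and vanishes at infinity, and $r'(a)=0$ in the symmetric case. By Sard's theorem and the inverse function theorem, there are an open interval $J\subset(0,\max r)$ and $C^1$ functions $x_1<\dots<x_N$ from $J$ to $\mathbb I$, with $N\ge1$ and non-vanishing derivatives, such that
\[
\{x\in\mathbb I:r(x)=\sigma\}=\{x_1(\sigma),\dots,x_N(\sigma)\},\qquad\sigma\in J .
\]

\begin{lemma}\label{L:sep}
There is $\sigma_0\in J$ for which the set
\[
\GG=\big\{u\in\XX:\ \text{the numbers }(u/g)(x_k(\sigma_0)),\ 1\le k\le N,\text{ are pairwise distinct}\big\}
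\]
has property {\rm(i)} of Proposition~\ref{P:control}.
\end{lemma}

\begin{proof}
Call a pair of distinct points $x,y\in\mathbb I\cap\{g\ne0\}$ \emph{inseparable} if $(\phi/g)(x)=(\phi/g)(y)$ for all functions $\phi=e^{it\partial_x^2}g_j$ with $0<t<1$ and $j\ge1$. For such a pair, put
\[
c=g(x)/g(y),\qquad m(\xi)=e^{ix\xi}-ce^{iy\xi}.
\]
The function $t\mapsto\int e^{-it\xi^2}m(\xi)\hat g_j(\xi)\,\dd\xi$ is holomorphic in the lower half-plane, continuous up to the real axis, and zero on $(0,1)$. It therefore vanishes identically. By uniqueness of the Fourier transform in the variable $\xi^2$,
\begin{equation}\label{odd}
m\hat g_j\ \text{ is an odd function for every }j .
\end{equation}

Suppose that $(x',y')$ is another inseparable pair, with $x'\ne x$ and with $|x-x'|$ and $|y-y'|$ smaller than $|x-y|/2$. Let $c'$ and $m'$ correspond to it. Applying \eqref{odd} to both pairs, we get $m(\xi)m'(-\xi)=m(-\xi)m'(\xi)$ almost everywhere on $\{\hat g\ne0\}$, and hence everywhere by analyticity. In other words, the measure
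\[
\big(\delta_{x-x'}+cc'\delta_{y-y'}\big)-\big(c'\delta_{x-y'}+c\,\delta_{y-x'}\big)
\]
is even. The first two atoms lie at distance less than $|x-y|/2$ from the origin. The last two lie farther away, on opposite sides of it. So each bracket is even. The second bracket gives $x+y=x'+y'$ and $c=c'$. Then $y-y'=-(x-x')\ne0$, and the first bracket gives $c^2=1$. It follows that $m(-\xi)=-ce^{-i(x+y)\xi}m(\xi)$, and \eqref{odd} becomes
\[
g_j=c\,g_j(x+y-\cdot)\quad\text{for every }j .
\]
Thus the noise is symmetric about the point $(x+y)/2\in\mathbb I$, which contradicts the definition of $\mathbb I$.

Consequently, for $k\ne l$, the levels $\sigma$ at which $(x_k(\sigma),x_l(\sigma))$ is inseparable form a discrete, hence countable, set. Choose $\sigma_0$ outside all these sets. The integrals in (i) form a real vector space. For $k\ne l$, the linear map $\phi\mapsto(\phi/g)(x_k(\sigma_0))-(\phi/g)(x_l(\sigma_0))$ does not vanish on this space, since otherwise it would vanish on all $S(t)g_j$, $0<t<1$. A real vector space is not a finite union of proper subspaces, so this one meets $\GG$.
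\end{proof}

\begin{lemma}\label{L:brackets}
Let $u\in C([0,T];H^4)$ be a solution driven by a rough path $\omega$. Let $w\in C([0,T];H^1)$ solve $\partial_tw=DB(u)w$, and suppose that $\langle w_t,ig\rangle=0$ for all $t$. Then
\begin{equation}\label{allP}
\int\psi(r)\,DP(u_t/g)[w_t/g]\,\dd x=0
\end{equation}
for every $t\in[0,T]$, every real $\psi\in C_c^\infty(0,\infty)$ and every real polynomial $P$ on $\mathbb C=\R^2$.
\end{lemma}

\begin{proof}
Consider the polynomial functionals $F:H^2\to\R$ whose gradient with respect to $\langle\cdot,\cdot\rangle$ is a continuous polynomial map $\nabla F:H^2\to L^2$. Let $\II$ be the space of those for which
\[
\langle\nabla F(u_t),w_t\rangle=0\quad\text{for all }t\in[0,T].
\]
We write $\partial_hF=\langle\nabla F,h\rangle$, so that $\nabla\partial_hF=D(\nabla F)h$.

\emph{Step 1: derivatives along the noise.} The function $U=u-\omega$ belongs to $C^1([0,T];H^2)$ and $\dot U=B(u)$. Also $w\in C^1([0,T];H^{-1})$, so interpolation gives $\|w_t-w_s\|\le C|t-s|^{1/2}$. Along the sequences in \eqref{rough},
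\[
(u_{t+\tau_n}-u_t)/b_n\to g_j\ \text{ in }H^2,\qquad (w_{t+\tau_n}-w_t)/b_n\to0\ \text{ in }L^2 .
\]
For $F\in\II$, divide the increment of $\langle\nabla F(u),w\rangle$ by $b_n$ and pass to the limit. This gives $\langle\nabla\partial_{g_j}F(u_t),w_t\rangle=0$ for rational $t$, and by continuity for all $t$. So $\II$ is stable under every $\partial_{g_j}$. By Taylor's formula, $\langle\nabla F(u_t+h),w_t\rangle=0$ for all $h$ in the closed real span of the $g_j$. The choice $h=\omega_s-\omega_t$ yields
\begin{equation}\label{frozen}
\langle\nabla F(U_t+\omega_s),w_t\rangle=0\quad\text{for all }s,t\in[0,T].
\end{equation}

\emph{Step 2: a pointwise bracket.} Call $F$ \emph{local} if $F(u)=\int f(x,u(x))\,\dd x$, where $f$ is a polynomial in $\operatorname{Re}u$ and $\operatorname{Im}u$ with coefficients in $H^2(\R;\R)$. Terms of degree zero are discarded, and we identify $F$ with $f$. For local $F$, the gradient is a polynomial map from $H^2$ to $H^2$. Therefore $\partial_BF(u):=\langle\nabla F(u),B(u)\rangle$ has the gradient
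\[
\nabla\partial_BF(u)=D(\nabla F)(u)B(u)+DB(u)^*\nabla F(u),
\]
which is a continuous polynomial map from $H^2$ to $L^2$.

Let $F\in\II$ be local. Differentiating \eqref{frozen} in $t$ at $t=s$ shows that $\partial_BF\in\II$. The same applies to the local functional $\partial_gF$. Together with Step~1, this gives
\[
\partial_g\partial_BF-\partial_B\partial_gF=\langle\nabla F(u),DB(u)g\rangle\in\II .
\]
This functional is again local, because $g''\in H^2$. Thus the local elements of $\II$ are stable under two vector fields on the plane $\{u\in\mathbb C\}$, in which $x$ is only a parameter:
\[
X=g,\qquad Y=ig''-\alpha g-i(2|u|^2g+u^2\bar g).
\]
Where $g(x)\ne0$, we use the coordinates $u/g=p+iq$. In them,
\begin{gather*}
X=\partial_p,\qquad r^{-1}Y=2pq\,\partial_p-(3p^2+q^2)\partial_q+c_1(x)\partial_p+c_2(x)\partial_q,\\
[X,Y]=rY_1,\qquad Y_1:=2q\,\partial_p-6p\,\partial_q,
\end{gather*}
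with $c_1+ic_2=(ig''/g-\alpha)/r$. Where $g(x)=0$, the field $[X,Y]$ vanishes.

\emph{Step 3: linear functionals.} The hypothesis says that $rq\in\II$. Applying $[X,Y]$ repeatedly, we find that $r^{2k+1}q$ and $r^{2k+2}p$ belong to $\II$ for all $k\ge0$. That is,
\[
\langle r^{2k}ig,w_t\rangle=\langle r^{2k+1}g,w_t\rangle=0 .
\]
For $\psi\in C_c^\infty(0,\infty)$, the functions $\psi(r)/r$ and $\psi(r)/r^2$ are uniform limits of polynomials in $r^2$. Hence $\psi(r)q$ and $\psi(r)p$ belong to $\II$.

\emph{Step 4: all polynomials.} Let $\JJ$ be the space of polynomials $f$ in $p,q$, with coefficients in $H^2_{\rm loc}(\{g\ne0\})$, such that $\psi(r)f\in\II$ for all $\psi\in C^\infty_c(0,\infty)$. It contains $p$ and $q$. The vector fields in $(p,q)$ that preserve $\JJ$ form a Lie algebra $\mathfrak g$, which contains $\partial_p$ and $r^{-1}Y$. It therefore contains
\[
Y_1=[\partial_p,r^{-1}Y],\qquad \partial_q=-\tfrac16[\partial_p,Y_1],\qquad
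H:=p\,\partial_p-q\,\partial_q=\tfrac12[\partial_q,r^{-1}Y].
\]
The fields $p^kq^l\partial_p$ and $p^kq^l\partial_q$ are eigenvectors of $\operatorname{ad}_H$, with eigenvalues $k-l-1$ and $k-l+1$. Hence
\[
(\operatorname{ad}_H^2-1)(r^{-1}Y)=-24p^2\partial_q,\qquad(\operatorname{ad}_H-2)Y_1=-8q\,\partial_p,
\]
and both $p^2\partial_q$ and $q\,\partial_p$ lie in $\mathfrak g$. If $\JJ$ contains all monomials of degree $k\ge1$, it contains $p^2\partial_q(p^{k-1}q)=p^{k+1}$. Repeated application of $q\,\partial_p$ then gives all monomials of degree $k+1$. So $\JJ$ contains every polynomial $P(p,q)$, which is \eqref{allP}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:control}]
The set $\GG$ of Lemma~\ref{L:sep} is open, is invariant under positive multiples, and satisfies (i). To prove (ii), write an element of $\XX$, the dual of $\XX^{-1}$, as $ib$, and suppose that it annihilates $\AAA^{u,u}(\mathscr C)$. Then $\langle\RR^{u,u}(T,t)g,ib\rangle=0$ for all $t$. By \eqref{dual}, the solution $w_t=\RR^{u,u}(t,T)b$ satisfies $\langle w_t,ig\rangle=0$, so Lemma~\ref{L:brackets} applies.

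In the symmetric case the integrand in \eqref{allP} is even about $a$. In both cases we may therefore integrate over $\mathbb I$ only. Taking $\psi$ supported in $J$, changing variables and using continuity, we obtain
\[
\sum_{k=1}^N|x_k'(\sigma)|\,DP\big((u_t/g)(x_k(\sigma))\big)\big[(w_t/g)(x_k(\sigma))\big]=0
\]
for all $t$, all $\sigma\in J$ and all $P$. Let $u_{t_0}\in\GG$. For $(t,\sigma)$ near $(t_0,\sigma_0)$, the $N$ points at which $DP$ is evaluated are distinct, so the values of $DP$ there can be prescribed arbitrarily. It follows that $w_t(x_1(\sigma))=0$ for all such $(t,\sigma)$. Thus $w$ vanishes on an open rectangle. By Lemma~\ref{L:UCP}, $w_t=0$ for some $t$, and hence $b=0$.
\end{proof}

\section{Proof of the Main Theorem}\label{S:4}

The last assertion of the theorem is contained in Lemma~\ref{L:reg}. In Subsection~\ref{S:41} we show that the linearized equation is controllable on most time blocks, and construct a coupling on one block. Subsection~\ref{S:42} shows that this coupling contracts a suitable distance, and Subsection~\ref{S:43} deduces uniqueness and \eqref{mixing}.

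\subsection{Construction of the coupling}\label{S:41}

Call a point of $\mathcal O_T\cap(\XX^{3/4}\times E_T)$ \emph{controllable} if the corresponding solution $u$ is such that $\AAA^{u,u}(\mathscr C)$ is dense in $\XX^{-1}$. At such a point, the compact operator $\RR^{u,u}(T,0)-S(T)$ can be approximated in $\mathcal L(\XX^{-1})$ by finite-rank operators with range in $\AAA^{u,u}(\mathscr C)$. Since $\|S(T)\|=e^{-\alpha T}$, there is a bounded finite-rank operator $K:\XX^{-1}\to\mathscr C$ such that
\begin{equation}\label{K}
\|\RR^{u,v}(T,0)+\AAA^{u,v}K\|_{\mathcal L(\XX^{-1})}<e^{-\alpha T/2}
\end{equation}
for $v=u$. By Proposition~\ref{P:R}(i), the point is the center of an open ball $\mathcal B\subset\XX^{3/4}\times E_T$ such that $3\mathcal B\subset\mathcal O_T$ and \eqref{K} holds for any two solutions with data in $3\mathcal B$. By separability, countably many of these balls $\mathcal B_1,\mathcal B_2,\dots$ cover all controllable points. Let $K_1,K_2,\dots$ be the corresponding operators, and set
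\[
\UU_n=\mathcal B_1\cup\dots\cup\mathcal B_n,\qquad \mathsf p_n(u)=\WW\{\omega:(u,\omega)\notin\UU_n\}.
\]

\begin{lemma}\label{L:freq}
For every $\varepsilon>0$ there is $T_\varepsilon$ such that, for each $T\ge T_\varepsilon$, one can find $n\ge1$ with
\begin{equation}\label{freq}
\frac1n\sum_{k=0}^{n-1}\PPP_{kT}\mathsf p_n(u)\le2\varepsilon+\frac{V(u)}T,\qquad u\in\XX .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: reaching $\GG$.} Let $h$ and $\phi=\int_0^1S(1-s)\dot h_s\dd s\in\GG$ be as in Proposition~\ref{P:control}(i). For small $\epsilon>0$, the solution with data $(0,\epsilon h)$ equals $\epsilon\phi+O(\epsilon^3)$ in $H^1$ at time $1$, and so lies in $\GG$. The same holds for all nearby data, and $\epsilon h$ is in the support of $\WW$. Hence $P_1(\cdot,\GG)$ is bounded below by a positive number near the origin of $\XX$. By Lemma~\ref{L:irr}, there are $m\ge1$ and $\kappa>0$, independent of $T$, such that
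\[
P_m(u,\GG)\ge\kappa\quad\text{for all }u\in\XX\text{ with }V(u)\le2\CC_1/\varepsilon .
\]
Here $\CC_1$ is the constant of Lemma~\ref{L:exp}.

\emph{Step 2: invariant measures.} Let $\mu\in\mathcal P(\XX)$ satisfy $\PPP_T^*\mu=\mu$, and consider the solution with initial law $\mu$. By Lemma~\ref{L:reg}, $\PP\{V(u_t)>2\CC_1/\varepsilon\}\le\varepsilon/2$ for all $t$. Let $a_k$ be the probability that $u_{jm}\notin\GG$ for all $1\le j\le k$. The Markov property gives $a_{k+1}\le a_k-\kappa(a_k-\varepsilon/2)$, so $a_k\le\varepsilon/2+(1-\kappa)^k$. Choose $k$ with $(1-\kappa)^k\le\varepsilon/2$, and put $T_\varepsilon=km$.

By Lemma~\ref{L:reg} again, almost surely $u\in C([0,T];\XX^4)$. For $T\ge T_\varepsilon$, Proposition~\ref{P:control}(ii) therefore gives
\begin{equation}\label{most}
\lim_{l\to\infty}(\mu\otimes\WW)(\UU_l)\ge1-\varepsilon .
\end{equation}

\emph{Step 3: arbitrary initial points.} Suppose that for every $n$ inequality \eqref{freq} fails at some point $u^n$. Its left-hand side is at most $1$, so $V(u^n)\le T$. The measures $\mu_n=\frac1n\sum_{k<n}P_{kT}(u^n,\cdot)$ satisfy $(\mu_n\otimes\WW)(\UU_l)\le1-2\varepsilon$ for $n\ge l$. By Lemma~\ref{L:tight}, a subsequence converges weakly on $\XX^{3/4}$ to a $\PPP_T^*$-invariant measure $\mu\in\mathcal P(\XX)$. Since $\UU_l$ is open, $(\mu\otimes\WW)(\UU_l)\le1-2\varepsilon$ for every $l$. This contradicts \eqref{most}.
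\end{proof}

\begin{lemma}\label{L:couple}
Given $T$ and $n$, there are $\delta_0,C>0$ with the following property. Let $u_0,v_0\in\XX$ and $\|u_0-v_0\|_{3/4}\le\delta_0$. There are random paths $\omega,\omega'$, each of law $\WW$ and depending measurably on $(u_0,v_0)$, such that the solutions with data $(u_0,\omega)$ and $(v_0,\omega')$ satisfy
\[
\PP\big\{\|u_T-v_T\|_{-1}>e^{\ell}\|u_0-v_0\|_{-1}\big\}\le C\|u_0-v_0\|_{-1}.
\]
Here $\ell=-\alpha T/2$ if $(u_0,\omega)\in\UU_n$, and $\ell=\Lambda(u)+\Lambda(v)$ otherwise.
\end{lemma}

\begin{proof}
Choose Lipschitz functions $\phi_j$ with values in $[0,1]$, equal to $1$ on $\mathcal B_j$ and to $0$ outside $2\mathcal B_j$. Put $\chi_j=\phi_j\prod_{l<j}(1-\phi_l)$. Then $\sum_{j\le n}\chi_j\le1$, with equality on $\UU_n$. Define
\[
\Psi(\omega)=\omega+\sum_{j=1}^n\chi_j(u_0,\omega)K_j(v_0-u_0),\qquad \epsilon=\|u_0-v_0\|_{-1}.
\]
The map $\Psi-\mathrm{Id}$ takes values in a fixed finite-dimensional subspace of $\mathscr C$. Its supremum and its Lipschitz constant are at most $C\epsilon$. So $\Psi$ is a bi-Lipschitz bijection of $E_T$ when $\delta_0$ is small.

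Take a basis $\eta_lg$, $l\le L$, of that subspace with the $\dot\eta_l$ orthonormal in $L^2(0,T)$. Then $W=\sum y_l\eta_lg+W''$, where the vector with components $y_l=\int_0^T\dot\eta_l\,\dd\beta_1$ has the standard Gaussian density $G$ and is independent of $W''$. For fixed $W''$, the map $\Psi$ acts as $y\mapsto y+\varphi(y)$, with $\sup|\varphi|+\operatorname{Lip}\varphi\le C\epsilon$. By a change of variables, the distance between the conditional laws of $\Psi(W)$ and $W$ is at most
\[
\int_{\R^L}\big|G(y)-G(y+\varphi(y))\det(I+D\varphi(y))\big|\,\dd y\le C\epsilon .
\]
Hence $\|\Psi_*\WW-\WW\|_{\rm var}\le C\epsilon$.

Maximal couplings can be chosen measurably in a parameter \cite[Section~1.2]{KS12}. Take one, $(\omega'',\omega')$, for the pair $(\Psi_*\WW,\WW)$, and set $\omega=\Psi^{-1}(\omega'')$. Both $\omega$ and $\omega'$ have law $\WW$, and $\omega'=\Psi(\omega)$ outside an event of probability at most $C\epsilon$. When this equality holds, \eqref{diff} gives
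\[
v_T-u_T=\Big[\sum_j\chi_j\big(\RR^{u,v}(T,0)+\AAA^{u,v}K_j\big)+\Big(1-\sum_j\chi_j\Big)\RR^{u,v}(T,0)\Big](v_0-u_0).
\]
If $\chi_j(u_0,\omega)\ne0$ and $\delta_0$ is small, both sets of data lie in $3\mathcal B_j$. The claim now follows from \eqref{K} and Proposition~\ref{P:R}(iii).
\end{proof}

\subsection{Contraction estimates}\label{S:42}

Write $\VV(u,v)=V(u)+V(v)$, and $\VV_t=\VV(u_t,v_t)$ along a pair of solutions.

\begin{proposition}\label{P:contr}
There are an integer $T$ with $e^{-\alpha T/2}\le1/4$, numbers $\theta,\delta\in(0,1]$, and a Borel function $\Theta\ge0$ on $\XX^2$, bounded on bounded sets, such that
\[
d(u,v):=1\wedge\delta^{-1}\big(e^{\Theta(u,v)}\|u-v\|_{-1}\big)^\theta
\]
has the following property. If $d(u_0,v_0)<1$, the solutions issued from $u_0$ and $v_0$ can be coupled on $[0,T]$, measurably in $(u_0,v_0)$, so that
\[
\E\,d(u_T,v_T)\le(1-\theta/4)\,d(u_0,v_0).
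\]
\end{proposition}

\begin{proof}
\emph{Step 1: choice of $T$ and $\Theta$.} By \eqref{expL} and the inequalities of Minkowski and H\"older, there is $\CC_2$, independent of $T$, such that
\begin{equation}\label{Lam}
\big(\E\Lambda(u)^2\big)^{1/2}\le\CC_2(V(u_0)+T),\qquad \E e^{\theta\Lambda(u)}\le e^{\theta\CC_2(V(u_0)+T)}\quad\text{for }0\le\theta\le c/T .
\end{equation}
For the coupling of Lemma~\ref{L:couple}, the Cauchy--Schwarz inequality gives
\begin{equation}\label{Eell}
\E\ell\le-\frac{\alpha T}2+\Big(\CC_2(\VV_0+2T)+\frac{\alpha T}2\Big)\sqrt{\mathsf p_n(u_0)}
\le-\frac{\alpha T}4+\CC_3\big(\VV_0+T\mathsf p_n(u_0)\big),
\end{equation}
where $\CC_3\ge\CC_2$ depends on neither $T$ nor $n$. Put $\varepsilon=\alpha/(16\CC_3)$. Fix $T\ge T_\varepsilon$ such that $e^{-\alpha T/2}\le1/4$ and $\alpha T/8\ge8\CC_1\CC_3+1$, and take $n$ from Lemma~\ref{L:freq}. The function
\[
\pi=\frac1n\sum_{j=0}^{n-1}\sum_{k=0}^{j-1}\PPP_{kT}\mathsf p_n
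\]
satisfies $0\le\pi\le n$ and
\begin{equation}\label{corr}
\mathsf p_n+\PPP_T\pi-\pi=\frac1n\sum_{j=0}^{n-1}\PPP_{jT}\mathsf p_n\le2\varepsilon+V/T .
\end{equation}
We define
\[
\Theta(u,v)=4\CC_3\VV(u,v)+\CC_3T\pi(u).
\]

\emph{Step 2: large energy.} Let $Z^*=\Lambda(u)+\Lambda(v)+\Theta(u_T,v_T)-\Theta(u_0,v_0)$. By \eqref{Lam}, \eqref{expV} and H\"older's inequality, there are $\theta_0\in(0,1]$ and $\CC_4$ such that, for any coupling of the two solutions,
\begin{equation}\label{Zstar}
\E e^{\theta Z^*}\le e^{\theta(\CC_4+(\CC_2-3\CC_3)\VV_0)}\le e^{\theta(\CC_4-\CC_3\VV_0)},\qquad0\le\theta\le\theta_0 .
\end{equation}
If $\VV_0>R:=(\CC_4+1)/\CC_3$, we drive both solutions by the same noise. Then \eqref{diff} and Proposition~\ref{P:R}(iii) give
\[
\E\,d(u_T,v_T)\le\E e^{\theta Z^*}d(u_0,v_0)\le e^{-\theta}d(u_0,v_0),
\]
which is enough.

\emph{Step 3: bounded energy.} Let $\VV_0\le R$. Since $d(u_0,v_0)<1$,
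\begin{equation}\label{small}
\|u_0-v_0\|_{-1}\le\delta\,d(u_0,v_0).
\end{equation}
By interpolation with the $H^1$-bound, $\|u_0-v_0\|_{3/4}\le C\delta^{1/8}$. So Lemma~\ref{L:couple} applies when $\delta$ is small. Put $Z=\ell+\Theta(u_T,v_T)-\Theta(u_0,v_0)$. From \eqref{expV} we have $\E\VV_T\le\VV_0/4+2\CC_1$. Together with \eqref{Eell} and \eqref{corr}, this yields
\[
\E Z\le-\frac{\alpha T}4+2\CC_3\varepsilon T+2\CC_3\VV_0-3\CC_3\VV_0+8\CC_1\CC_3\le-1 .
\]
Moreover, $-C\le Z\le Z^*$. By \eqref{Zstar} and Taylor's formula, $\E e^{\theta Z}\le1-\theta+C\theta^2$ for $\theta\le\theta_0/2$, with $C$ independent of $\delta$ and of the initial points. Fix $\theta$ so small that this is at most $1-\theta/2$. Lemma~\ref{L:couple} and \eqref{small} then give
\[
\E\,d(u_T,v_T)\le(1-\theta/2+C\delta)\,d(u_0,v_0),
\]
and it remains to take $\delta$ small.
\end{proof}

\subsection{End of the proof}\label{S:43}

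\emph{Step 1: convergence in $H^{-1}$.} We follow the proof of the weak Harris theorem of \cite{HMS11}. The distance $d$ is at most $1/2$ near the origin of $\XX^2$. By Lemma~\ref{L:irr}, there is a multiple $t_*$ of $T$ such that two solutions with $\VV_0\le8\CC_1$, driven by the same noise, satisfy $d(u_{t_*},v_{t_*})\le1/2$ with probability bounded away from zero.

We couple two solutions on $[0,t_*]$ as follows. If $d(u_0,v_0)=1$, we use the same noise throughout. If $d(u_0,v_0)<1$, we use Proposition~\ref{P:contr} on each block of length $T$ that starts with $d<1$, and the same noise on the other blocks. In the second case $\E\,d$ contracts on the first block and does not increase afterwards. Hence there is $c>0$ such that
\[
\E\,d(u_{t_*},v_{t_*})\le(1-c)\,d(u_0,v_0)\quad\text{if } d(u_0,v_0)<1\text{ or }\VV_0\le8\CC_1 .
\]
In all cases $\E\VV_{t_*}\le\VV_0/4+2\CC_1$. Let $D=(d\,(1+\kappa\VV))^{1/2}$ with $\kappa>0$. By the Cauchy--Schwarz inequality,
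\[
\big(\E D(u_{t_*},v_{t_*})\big)^2\le\max\Big\{(1-c)(1+2\kappa\CC_1),\ \frac{1+4\kappa\CC_1}{1+8\kappa\CC_1}\Big\}D(u_0,v_0)^2 ,
\]
where the second entry covers the case $d(u_0,v_0)=1$, $\VV_0>8\CC_1$. The maximum is less than $1$ for small $\kappa$. Iterating, and using $D(u,v)\ge1\wedge\|u-v\|_{-1}$, we obtain
\[
\E\big(1\wedge\|u_t-v_t\|_{-1}\big)\le Ce^{-c_1t}\VV_0^{1/2},\qquad t\in t_*\mathbb N,
\]
for some $c_1>0$.

\emph{Step 2: convergence in $H^1$.} Split $u_t-v_t$ at a frequency $M\ge1$, and use \eqref{gain} for the high frequencies. This gives
\[
\E\big(1\wedge\|u_t-v_t\|_1\big)\le C\big(M^2e^{-c_1t}+e^{-\alpha t}+M^{-3/8}\big)\VV_0^9 .
\]
Take $M=e^{c_1t/3}$. The left-hand side is at most $1$, so it is also bounded by the $18$th root of the right-hand side. Therefore, for some $\gamma>0$,
\begin{equation}\label{two}
\|P_t(u_0,\cdot)-P_t(v_0,\cdot)\|^*_{L(H^1)}\le Ce^{-\gamma t}\VV_0^{1/2},\qquad u_0,v_0\in\XX,
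\end{equation}
for $t\in t_*\mathbb N$. The Markov property and \eqref{expV} extend this to all $t\ge0$.

\emph{Step 3: the stationary measure.} By \eqref{two} and \eqref{expV}, the family $P_t(0,\cdot)$ is Cauchy as $t\to\infty$ in the complete metric space $\mathcal P(\XX)$. Its limit $\nu$ is stationary by the Feller property. By Lemma~\ref{L:reg}, $V$ is integrable for every stationary measure. Integrating \eqref{two} against $\lambda(\dd u_0)\nu(\dd v_0)$ and using $V(u)^{1/2}\le C(1+\|u\|_1)$, we get \eqref{mixing}. Taking for $\lambda$ any stationary measure in $\mathcal P(\XX)$ proves uniqueness. \qed

\appendix
\refstepcounter{section}
\section*{Appendix}
\addcontentsline{toc}{section}{Appendix}

\subsection{Exponential moments}

\begin{lemma}\label{L:exp}
There are $\eta,\CC_1>0$ such that, for all $u_0\in H^1$, $t\ge0$, integers $k\ge0$ and $0\le\theta\le\eta$,
\begin{align}
\E e^{\theta V(u_t)}&\le\exp\big\{\theta\big(e^{-\alpha t/2}V(u_0)+\CC_1\big)\big\},\label{expV}\\
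\E e^{\theta\Lambda_k(u)}&\le\exp\big\{\theta\CC_1\big(e^{-\alpha k/2}V(u_0)+1\big)\big\}.\label{expL}
\end{align}
\end{lemma}

\begin{proof}
By continuous dependence and Fatou's lemma, we may assume that $u_0\in H^4$. This justifies the computations below. We write $V_t=V(u_t)$.

\emph{Step 1: mass and energy.} It\^o's formula for $\|u\|^4$ and $\mathcal H(u)$ gives
\[
\dd(V^2)\le(-2\alpha V^2+CV)\,\dd t+\big\langle4\|u\|^2u-\partial_x^2u+|u|^2u,\dd W\big\rangle .
\]
The quadratic variation of the last term has density at most $C(\|u\|^6+\|\partial_xu\|^2+\|u\|_{L^4}^6)\le CV^3$. By concavity of the square root,
\begin{equation}\label{dV}
\dd V\le(-\alpha V+C)\,\dd t+\dd M,\qquad\dd\langle M\rangle\le CV\dd t,
\end{equation}
with a continuous local martingale $M$. Fix $t$ and let $\widetilde M_s=\int_0^se^{\alpha(\tau-t)/2}\dd M_\tau$. Then \eqref{dV} implies
\[
V_t\le e^{-\alpha t/2}V_0+C+\widetilde M_t-c\langle\widetilde M\rangle_t .
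\]
This proves \eqref{expV}, because $\exp\{\theta(\widetilde M-c\langle\widetilde M\rangle)\}$ is a supermartingale for $\theta\le2c$. Similarly, $V_t\le V_0+Ct+M_t-c\langle M\rangle_t$, and the supermartingale inequality gives
\begin{equation}\label{supV}
\PP\Big\{\sup_{t\le1}V_t>V_0+C+y\Big\}\le e^{-2cy},\qquad y\ge0 .
\end{equation}

\emph{Step 2: the interaction Morawetz identity.} Let $\rho=|u|^2$ and $j=\operatorname{Im}(\bar u\,\partial_xu)$. Following \cite{PV09,CGT09}, put
\[
\mathcal M(u)=\iint_{y<x}\rho(y)j(x)\,\dd y\,\dd x .
\]
Without damping and noise, $\partial_t\rho=-2\partial_xj$ and $\partial_tj=-\partial_x(2|\partial_xu|^2-\frac12\partial_x^2\rho+\frac12\rho^2)$. Since $\rho|\partial_xu|^2=j^2+\frac14(\partial_x\rho)^2$, integration by parts yields
\[
D\mathcal M(u)B(u)=\mathcal D(u)-4\alpha\mathcal M(u),\qquad\mathcal D(u)=\int\big((\partial_x\rho)^2+\tfrac12\rho^3\big)\dd x .
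\]
The functional $\mathcal D$ controls the supremum norm:
\[
\|u\|_{L^\infty}^5\le\tfrac52\int\rho^{3/2}|\partial_x\rho|\,\dd x\le C\mathcal D(u).
\]
As $\|u\|\le V^{1/2}$ and $\|\partial_xu\|\le\sqrt2\,V$, we also have
\[
|\mathcal M(u)|\le CV^{5/2},\qquad|D\mathcal M(u)h|\le CV^2\|h\|_1,\qquad|D^2\mathcal M(u)(h,h)|\le CV^{3/2}\|h\|_1^2 .
\]
It\^o's formula for $\mathcal M(u_t)$ therefore gives
\[
\int_0^1\|u_t\|^5_{L^\infty}\dd t\le C\sup_{t\le1}V_t^{5/2}+C|M'_1|,\qquad\langle M'\rangle_1\le C\sup_{t\le1}V_t^4,
\]
with a continuous local martingale $M'$.

\emph{Step 3: tails.} Let $L=V_0+C+y$, with $C$ as in \eqref{supV}. By the exponential martingale inequality,
\[
\PP\Big\{|M'_1|>L^{5/2},\ \sup_{t\le1}V_t\le L\Big\}\le2e^{-cL^5/L^4}\le2e^{-cy}.
\]
Outside this event and the one in \eqref{supV}, we have $\int_0^1\|u_t\|_{L^\infty}^5\dd t\le CL^{5/2}$, and so $\Lambda_0(u)\le CL$ by H\"older's inequality. Since $V_0\ge1$, it follows that $\E e^{\theta\Lambda_0}\le e^{C\theta V_0}$ for some $\theta>0$. Jensen's inequality extends this to all smaller $\theta$. The Markov property at time $k$ and \eqref{expV} now give \eqref{expL}.
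\end{proof}

\subsection{Accessibility of the origin}

\begin{lemma}\label{L:irr}
For any $R,\epsilon>0$ and every sufficiently large integer $T$, there is a set of paths of positive $\WW$-measure on which every solution with $V(u_0)\le R$ exists up to time $T$ and satisfies $\|u_T\|_1\le\epsilon$.
\end{lemma}

\begin{proof}
For $\omega=0$, the mass and the energy decay at least like $e^{-2\alpha t}$. So $\|u_t\|_1\le C_Re^{-\alpha t}$, which is at most $\epsilon/2$ at $t=T$ when $T$ is large. By \eqref{mild} and Gronwall's inequality in $H^1$, the solution with data $(u_0,\omega)$ stays within $\epsilon/2$ of this one on $[0,T]$ if $\|\omega\|_{E_T}$ is small, uniformly for $V(u_0)\le R$. Every ball about the origin of $E_T$ has positive measure.
\end{proof}

\subsection{Regularity and tightness}

The next lemma is a stochastic form of the asymptotic smoothing known for the deterministic damped equation \cite{Gou96}.

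\begin{lemma}\label{L:reg}
For all $u_0\in H^1$ and $t\ge0$,
\begin{equation}\label{gain}
\E\|u_t-S(t)u_0\|_{11/8}\le CV(u_0)^9 .
\end{equation}
If $\mu\in\mathcal P(H^1)$ and $\PPP_T^*\mu=\mu$ for some $T$, then $\int V\dd(\PPP_t^*\mu)\le\CC_1$ for all $t\ge0$, and $\int\|u\|_4^m\,\mu(\dd u)<\infty$ for all $m\ge1$.
\end{lemma}

\begin{proof}
Let $I_k=[k,k+1]$. By \eqref{max}, \eqref{mild} and the embedding of $E_1$,
\begin{equation}\label{bracket}
[u]_{1,I_k}\le C\big(\Lambda_k(u)^3+\|W_{k+\cdot}-W_k\|_{E_1}\big).
\end{equation}
Split Duhamel's integral into unit intervals and apply Lemma~\ref{L:smooth}. For $1\le s\le29/8$, this gives
\begin{equation}\label{boot}
\|u_t-S(t)u_0\|_{s+3/8}\le\Big\|\int_0^tS(t-\tau)\,\dd W_\tau\Big\|_4+C\sum_{0\le k\le t}e^{-\alpha(t-k)}[u]^3_{s,I_k}.
\end{equation}
All moments of the first term on the right are bounded uniformly in $t$. So \eqref{gain} follows from \eqref{bracket} and \eqref{expL}.

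Let $\mu$ be $\PPP_T^*$-invariant. Integrate \eqref{expV} at time $kT$ against $\mu$, after truncating both sides at a level $L$. Letting $k\to\infty$ and then $L\to\infty$, we get $\int e^{\eta V}\dd\mu\le e^{\eta\CC_1}$. The same holds for $\PPP_t^*\mu$, which is also $\PPP_T^*$-invariant. Jensen's inequality gives the bound on the mean of $V$.

Consider now the solution with initial law $\mu$. Suppose that all moments of $\|u_t\|_s$ are bounded uniformly in $t$; we have just seen this for $s=1$. By \eqref{bracket} and \eqref{boot}, the same is true of $\|u_t-S(t)u_0\|_{s+3/8}$. As $k\to\infty$, the law of $u_{t+kT}-S(t+kT)u_0$ converges weakly on $H^1$ to the law of $u_t$. By lower semicontinuity of the norm, all moments of $\|u_t\|_{s+3/8}$ are bounded uniformly in $t$. Eight such steps reach $s=4$.
\end{proof}

\begin{lemma}\label{L:tight}
Let $(u^n)$ be bounded in $\XX$, and let $\mu_n=\frac1n\sum_{k<n}P_{kT}(u^n,\cdot)$. Then $(\mu_n)$ is tight on $\XX^{3/4}$. Each of its limit points belongs to $\mathcal P(\XX)$ and is $\PPP_T^*$-invariant.
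\end{lemma}

\begin{proof}
By \eqref{expV}, the solutions issued from the $u^n$ satisfy $\E\|u_t\|_1^2\le C$, uniformly in $n$ and $t$. Let $\chi_L(x)=\chi(x/L)$, where $\chi$ is smooth, takes values in $[0,1]$, vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. It\^o's formula gives
\[
\frac{\dd}{\dd t}\E\int\chi_L|u_t|^2\dd x\le-2\alpha\,\E\int\chi_L|u_t|^2\dd x+\frac CL+\sum_j\int\chi_L|g_j|^2\dd x .
\]
Hence the $\mu_n$-mean of $\int\chi_L|u|^2\dd x$ is at most $C/n+\epsilon_L$, where $\epsilon_L\to0$ as $L\to\infty$. For each fixed $n$ this mean also tends to zero as $L\to\infty$, so it does so uniformly in $n$. A bounded subset of $H^1$ with uniformly small $L^2$-tails is relatively compact in $H^{3/4}$, and tightness follows.

A limit point $\mu$ is concentrated on $\XX$ by lower semicontinuity of $\|\cdot\|_1$. The map $(u_0,\omega)\mapsto u_T\in H^{3/4}$ is continuous on the open set $\mathcal O_T$, which has full $(\mu\otimes\WW)$-measure. So $\PPP_T^*\mu_n\to\PPP_T^*\mu$ along the subsequence. Since $\|\PPP_T^*\mu_n-\mu_n\|_{\rm var}\le1/n$, the measure $\mu$ is invariant.
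\end{proof}

\subsection{Unique continuation}

Results of the following type are classical; see \cite{SS87}. We give a short proof at the regularity we need, with a weight of the kind used in \cite{EKPV06}.

\begin{lemma}\label{L:UCP}
Let $I$ be an open interval, and let $w\in C(I;H^1)$ satisfy $|(i\partial_t+\partial_x^2)w|\le C|w|$. If $w=0$ on $I\times I'$ for a non-empty open interval $I'$, then $w=0$ on $I\times\R$.
\end{lemma}

\begin{proof}
We may assume that $I=(-\tau,\tau)$ and $0\in I'$. By symmetry it is enough to treat $w\mathbf 1_{x<0}$, which satisfies the same hypotheses and which we again call $w$. Let $\mathsf L=i\partial_t+\partial_x^2$. For $L,\kappa>0$, put
\[
\zeta(t)=L(1-t^2/\tau^2),\qquad y=x+\zeta(t),\qquad\Phi=\kappa y^2/2 .
\]
Then $e^\Phi\mathsf Le^{-\Phi}=\mathsf L_1+\mathsf L_2$, where $\mathsf L_1=i\partial_t+\partial_x^2+\Phi_x^2$ is symmetric and $\mathsf L_2=-i\Phi_t-2\Phi_x\partial_x-\Phi_{xx}$ is antisymmetric in $L^2(\R^2)$. A direct computation gives
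\[
[\mathsf L_1,\mathsf L_2]=\kappa(2i\partial_x-\zeta')^2+4\kappa^3y^2+\kappa y\zeta'' .
\]
Since $\|(\mathsf L_1+\mathsf L_2)f\|^2\ge([\mathsf L_1,\mathsf L_2]f,f)$, we obtain, for large $\kappa$,
\[
\kappa^3\|e^\Phi f\|^2_{L^2(\R^2)}\le2\|e^\Phi\mathsf Lf\|^2_{L^2(\R^2)}
\]
for all smooth $f$ with compact support in $\{y>1/2\}$. By mollification, it is enough that $f$ has such a support and that $f,\mathsf Lf\in L^2$.

Take $f=\chi(y)w$, where $\chi$ is smooth, vanishes for $y\le1$ and equals $1$ for $y\ge2$. The support of $f$ is compact in $I\times\R$. We have $|\mathsf Lf|\le C|f|+|[\mathsf L,\chi]w|$, and the last term is a function in $L^2$ supported in $\{1\le y\le2\}$. Hence $\|e^\Phi f\|_{L^2(\R^2)}\le Ce^{2\kappa}$ for all large $\kappa$. Letting $\kappa\to\infty$ shows that $w=0$ where $y>2$. As $L$ is arbitrary, $w=0$ on $I\times\R$.
\end{proof}

\end{document}
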